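\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\re{\mathbb{R}}
\def\M{\mathcal{M}}
\def\Ot{\widetilde O}
\def\sgn{\mathop{\rm sgn}}

\begin{document}
\title{Distributed Averaging and Optimization in Time $m^{5/4}$ under Arbitrary State-Dependent Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast $m$ agents can minimize a sum of private convex
functions when their communication network reacts to their states. The
graph at each step may be any function of the agents' memories and of
the entire past. We require that links be bidirectional and that the
graphs be jointly connected over windows of bounded length. With short
messages, the best published bounds for accurate averaging over such
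networks are quadratic in $m$ up to logarithmic factors, even when the
graphs are fixed in advance.

We give a randomized algorithm that computes the {\it exact} average in
expected time $m^{5/4}$, up to logarithmic factors. It reduces the
problem to the delivery of about $m^{3/8}$ numbers. For that task we
prove a second result: any $k$ items can be delivered to all agents in
time $mk^{2/3}$, up to logarithmic factors, whereas flooding takes time
$mk$. As a consequence, convex problems with private objectives and
private constraints can be solved to high accuracy in a number of steps
that grows as $m^{5/4}$.
\end{abstract}

\section{Introduction}

In teams of mobile robots, in sensor networks and in social groups, who
talks to whom depends on what the agents are doing. Lobel, Ozdaglar and
Feijer \cite{LOF} brought this feature into distributed optimization.
In their model, each link of a fixed backbone is available with a
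probability that decays with the distance between the estimates at its
ends. They proved that a projected subgradient method converges if its
stepsizes decrease fast enough, and that it can diverge otherwise. Their
work raises a quantitative question that is not tied to one algorithm or
one link model: {\it how fast can the agents optimize when the network
reacts to their states?}

The operation at the center of this question is the addition of $m$
numbers, one held by each agent. Nedi\'c, Olshevsky, Ozdaglar and
Tsitsiklis \cite{NOOT} showed that a load-balancing rule averages to
accuracy $\epsilon$ in $O(Bm^2\log(1/\epsilon))$ steps if the graphs are
jointly connected over windows of $B$ steps. Flooding the numbers one at
a time also takes $O(Bm^2)$ steps \cite{KLO}. On a fixed graph linear
time is possible \cite{Olsh}. On arbitrary time-varying graphs, we know
of no published method that combines short messages and high accuracy
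with an exponent below two.

In this paper we lower the exponent to $5/4$. We allow the strongest form
of state dependence: the network sees everything that the agents know,
including all their past coin tosses. With messages of polylogarithmic
size and $\Ot$ hiding logarithmic factors, our results are as follows.
\begin{itemize}
\item Any $k$ items held by different agents can be delivered to all
agents in $\Ot(Bmk^{2/3})$ steps (Theorem \ref{thm:diss}). In particular,
all-to-all exchange takes $\Ot(Bm^{5/3})$ steps.
\item The exact sum of $m$ integers of $b$ bits can be computed in
$\Ot(bBm^{5/4})$ expected steps (Theorem \ref{thm:sum}).
\item Convex problems in $\re^n$ with private constraint sets can be
solved in $\Ot(Bm^{5/4}n^2)$ expected steps, and smooth problems with
condition number $\kappa$ in $\Ot(Bm^{5/4}\sqrt\kappa)$ expected steps
(Theorem \ref{thm:opt}). Here a message also grows in proportion to $n$.
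\end{itemize}
The answers are always correct. Only the running times are random.

The first result comes from two procedures that the network cannot
obstruct at the same time. A message is encoded into many symbols, and
load balancing pushes distinct symbols away from the agents that know
the message. The network can stop this flow only by building a long
staircase of agents with slowly decreasing loads. Such a staircase holds
very many distinct symbols. Under a second procedure, which we call
pooling, many agents then learn a new symbol in every window.

For the second result, we split the numbers to be added into labeled
masses whose totals are known to their owners. Each mass is spread over
nearby agents. A random half of the labels is then deleted and the other
half doubled. The coins are tossed after the spreading, so the network
cannot bias the outcome, and the local errors are small. Repeating this
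step leaves few labels, whose totals are delivered to everyone, and a
remainder of half the original size.

Our paper is related to two strands of literature. The first studies
averaging and optimization. Olshevsky and Tsitsiklis \cite{OTlower} proved
a quadratic lower bound for smooth memoryless updates and asked what can
be gained from extra variables. Accelerated methods for time-varying
graphs \cite{Kovalev} use $O(\chi\sqrt\kappa\log(1/\epsilon))$ steps, where
the network condition number $\chi$ has order $m^2$ on line graphs.
Better bounds are known when the network varies slowly \cite{WAVE}.
Sampling methods \cite{MAS,KLO,CBLM} can run in linear time, but their time or
message size is polynomial in $1/\epsilon$.

The second strand studies dissemination in adversarial dynamic networks
and starts with Kuhn, Lynch and Oshman \cite{KLO}. Haeupler and Karger
\cite{HK} used network coding to improve on flooding. Their method takes
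linear time with messages of about $\sqrt m$ bits, but gains only
logarithmic factors with messages of polylogarithmic size. Dutta
{\it et al.}\ \cite{Dutta} proved a nearly quadratic lower bound for
uncoded broadcast, and a nearly linear upper bound from well-mixed
initial states when neighbors can interact. Augustine {\it et al.}\
\cite{Aug} obtained $\Ot(m^{3/2})$ with a centralized schedule for graphs
fixed in advance, and asked for a subquadratic distributed protocol.
Their focus is uncoded forwarding, while our protocol uses an erasure
code.

Several of our ingredients come from earlier work. The offer-and-accept
rule is from \cite{OT,NOOT}. Moving packets down a gradient of buffer
heights goes back to \cite{Slide,AL}, and \cite{Slide} combines it with
erasure codes. Progress is bounded by counting groups of agents with
different knowledge in \cite{Dutta}, load balancing creates such
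diversity in \cite{Aug}, and items are gathered into bundles in
\cite{HK}. Our spreading rule resembles the divisible sandpile
\cite{LP}, and random deletion with doubling is the ``Russian roulette''
of Monte Carlo simulation.

Section \ref{sec:model} describes the model. Section \ref{sec:info}
proves the dissemination bound. Section \ref{sec:opt} treats averaging
and optimization. Section \ref{sec:concl} lists what remains open.

\vskip 1pc
\noindent{\bf Notation and Basic Relations:}
\vskip .5pc

We write $[N]=\{1,\ldots,N\}$ and $y_+=\max\{y,0\}$. Unless stated
otherwise, $\Ot$ hides a fixed power of $\log m$. We assume that $m$
exceeds an absolute constant, since flooding suffices for bounded $m$.

We use Reed--Solomon codes. A message of $k$ elements of a field with at
least $N$ elements defines a polynomial of degree less than $k$. Its
{\it symbol} $p\in[N]$ consists of the index $p$ and the value of the
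polynomial at the $p$-th field element. Any $k$ distinct symbols determine
the message, and hence all symbols.

We also use the following Chernoff bound: a binomial variable $Z$
satisfies $P(Z\ge t)\le2^{-t}$ for $t\ge6E[Z]$.

\section{The Model}\label{sec:model}

\subsection{Optimization Model}

The agents are named $\M=\{1,\ldots,m\}$. Agent $i$ alone knows a convex
function $f_i:\re^n\to\re$ and a closed convex set $X_i\subseteq\re^n$. It
can evaluate $f_i$, a subgradient of $f_i$, and the projection $P_{X_i}$.
As in \cite{LOF}, the agents want to solve
\begin{equation}\label{eq:problem}
\hbox{minimize }\ f(x)=\sum_{i=1}^m f_i(x)\qquad
\hbox{subject to }\ x\in X=\bigcap_{i=1}^mX_i .
\end{equation}
We assume that a solution $x^*$ exists and write $f^*=f(x^*)$. We count
communication steps, and do not restrict local computation or memory.

\subsection{Network Communication Model}

Time is divided into steps $t=0,1,\ldots$, and the links at step $t$ form
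an undirected graph $G(t)$ on $\M$. A {\it window} is a block of steps
$rB,\ldots,(r+1)B-1$. Each agent knows its name, $m$, $B$ and $t$.

\begin{assumption}[State Dependence]\label{as:state}
The graph $G(t)$ is an arbitrary, possibly random, function of the inputs
and of everything that has happened before step $t$. It is independent
only of coins that have not yet been tossed.
\end{assumption}

\begin{assumption}[Connectivity]\label{as:conn}
The union of the graphs in each window is connected.
\end{assumption}

A {\it word} has $b+c\lceil\log_2m\rceil$ bits, where $b\ge1$ is the length
of an input and $c$ is a large absolute constant. We identify words with
the elements of a finite field.

\begin{assumption}[Short Messages]\label{as:msg}
A step consists of three successive exchanges over the links of $G(t)$.
In each exchange, an agent may send $O(\log^2m)$ words over each of its
links.
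\end{assumption}

These assumptions hold throughout the paper. The three exchanges let an
agent announce a value, make an offer and accept an offer, as in the
quadratic algorithm of \cite{NOOT}. In Section \ref{sec:info}, each
exchange needs only one broadcast of $O(1)$ words per agent.

In a {\it flood}, some agents start with values of $O(1)$ words, and every
agent keeps sending the smallest value it has seen. By Assumption
\ref{as:conn}, the smallest value is known to at least $\min\{g,m\}$
agents after $g$ windows. Unless a length is specified, a flood lasts $m$
windows. All agents then know the smallest value, or know that there is
none.

\subsection{Two Obstacles}

State dependence defeats two natural uses of randomness. First, partial
sums that travel as single tokens and merge when they meet may never
merge. At each step, the network can place the holders of two given
tokens at opposite ends of a line. Second, a random sample of agents
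need not stay spread through the network. Once the sample is drawn, the
network can move all of it to one end of a line. For these reasons, all
our bounds on the movement of information hold for every sequence of
graphs. Coins are used only to assign time slots and to select from data
that are already in place.

\section{Analysis of Information Exchange}\label{sec:info}

We first send one message of $k$ words, encoded into symbols $p\in[N]$.
An agent is {\it full} if it knows the message. An agent that has
collected $k$ symbols becomes full at the end of the step, and from then
on knows every symbol.

\subsection{Pooling of Symbols}

In this subsection we show that the agents that are not full cannot hold
many distinct symbols for long. We need a schedule that usually separates
the symbols of any one agent. Fix an integer $R\ge1$, and let
\[K=2^{16}k,\qquad H=\lceil\log_2(2RN(N+1))\rceil.\]
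A {\it schedule} is a family of maps $\phi_{r,u}:[N]\to[K]$, for $r\in[R]$
and $u\in[H]$. A set $A\subseteq[N]$ {\it blocks} the pair
$(r,p)\in[R]\times[N]$ if $\phi_{r,u}(p)\in\phi_{r,u}(A\setminus\{p\})$ for
at least $H/4$ values of $u$.

\begin{lemma}\label{lem:table}
There is a schedule for which every set of at most $k$ symbols blocks
fewer than $k$ pairs.
\end{lemma}

\begin{proof}
Choose all values independently and uniformly. Fix $A$ with $|A|\le k$ and
a set $Q$ of $k$ pairs, and let $Q_r=\{p:(r,p)\in Q\}$. For each $(r,u)$,
reveal the values of $\phi_{r,u}$ one at a time: first on $A\setminus Q_r$,
then on $A\cap Q_r$, then on $Q_r\setminus A$. Call the value at $p\in Q_r$
a {\it hit} if it equals an already revealed value at an element of $A$.
There are $kH$ trials, and each is a hit with conditional probability at
most $k/K=2^{-16}$.

Suppose that $p\in Q_r$ collides with another element of $A$ but is not a
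hit. Then $p$ is the first element of $A$ with its value, and the second
such element lies in $Q_r$ and is a hit. So there are at least half as many
hits as colliding trials. If $A$ blocks all of $Q$, there are therefore at least
$kH/8$ hits. This has probability at most
$2^{kH}2^{-16kH/8}=2^{-kH}$. There are at most $(N+1)^k(RN)^k$ choices of
$(A,Q)$, so the total failure probability is at most $2^{-k}$.
\end{proof}

The agents use the lexicographically first such schedule, and the network
may know it. {\it Pooling round} $r$ consists of $HK$ windows, indexed by
$(u,j)\in[H]\times[K]$. At the start of window $(u,j)$, each agent selects
the smallest symbol $p$ that it knows with $\phi_{r,u}(p)=j$, and it sends
$p$ throughout the window. It stays silent if it has no such symbol. Agents
remember the symbols they receive.

\begin{lemma}\label{lem:pool}
Run pooling rounds $1,\ldots,R$, allowing the agents to learn further
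symbols between rounds. Let $W_r$ be the number of symbols known, at the
start of round $r$, to some agent that is not full at the end of that
round. Let $\mathcal R$ be the set of rounds during which at most $k$
agents become full. Then
\[\sum_{r\in\mathcal R}W_r\le3mk+2^{18}kR .\]
\end{lemma}

\begin{proof}
Let $A_i$ be the set of symbols known to $i$ at the last window boundary at
which $i$ is not full, with $A_i=\emptyset$ if $i$ is full from the start.
Then $|A_i|<k$. Call a pooling window {\it quiet} if no agent becomes full
in it. Let $Y$ count the pairs consisting of a quiet window and a symbol
sent in it. We bound $Y$ from both sides.

Suppose that $q$ distinct symbols are sent in a quiet window. Group the
agents by the symbol they send, treating silence as the symbol $\infty$.
By Assumption \ref{as:conn}, at least $q-1$ different pairs of groups are
joined by a link. If groups $p<p'$ are joined, then the endpoint in group
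$p'$ did not know $p$ at the start of the window, and it learns $p$.
Different pairs of groups give different (agent, symbol) pairs. Each such
pair $(i,p)$ has $p\in A_i$, and it occurs in only one window. Hence
\[Y\le RHK+mk .\]

For $r\in\mathcal R$, at most $k$ windows of round $r$ are not quiet. Form a
set $A^r$ by choosing, for each such window $(u,j)$, one symbol of
$\phi_{r,u}^{-1}(j)$ if there is one. For each symbol $p$ counted by $W_r$,
fix an agent $i$ as in the definition of $W_r$. Discard $(r,p)$ if $A_i$
blocks it, if $A^r$ blocks it, or if $p\in A^r$. By Lemma \ref{lem:table},
at most $mk+2kR$ pairs are discarded in all. For each remaining pair, there
are at least $H/2$ values of $u$ for which $p$ collides with no other
element of $A_i\cup A^r$. For these $u$, the window $(u,\phi_{r,u}(p))$ is
quiet and $i$ sends $p$ in it. Hence
\[Y\ge\frac H2\Big(\sum_{r\in\mathcal R}W_r-mk-2kR\Big).\]
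The two bounds give the result.
\end{proof}

\subsection{Propagation of a Single Message}

We next supply the agents with distinct symbols. Fix an integer $\ell$.
Each agent that is not full keeps a stack of symbols, initially empty, and
its {\it height} $h_i$ is the size of this stack. A full agent always has
height $\ell$. An agent discards its stack when it becomes full.

In a {\it balancing step}, the agents announce their heights. Each agent
that has a neighbor lower than itself by at least two makes an offer to a
lowest neighbor. Each agent that receives offers accepts one from a highest
offering agent. An accepted offer moves one symbol from the stack of the
giver to the stack of the receiver. A full giver instead issues a new
symbol from a range of indices reserved for it.

Stacks have height less than $\ell$, and each agent discards at most one
stack. So at most $m\ell$ symbols are ever issued, and ranges of length
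$m\ell$ suffice. All symbols in the stacks are distinct. We measure
progress by
\[\Phi_j=\sum_{i=1}^m\min\{h_i,j\},\qquad 0<j<\ell .\]

\begin{lemma}\label{lem:balance}
The quantity $\Phi_j$ never decreases. Suppose that, at the start of a
window of balancing steps, some agent is full, some agent has height below
$j$, and no agent has height $j$. Then $\Phi_j$ increases by at least one
during the window.
\end{lemma}

\begin{proof}
In one step, each agent gives at most once and receives at most once. The
transfers therefore form disjoint paths along which heights fall by at
least two. On each path, the last agent gains one unit, the first loses one
unless it is full, and the other heights do not change. The first claim
follows because $\min\{\cdot,j\}$ is concave and nondecreasing, and because
becoming full raises an agent's height.

For the second claim, call an agent high or low according as its height is
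above or below $j$. Suppose that $\Phi_j$ stays constant. Then no low agent
becomes full, and no path runs from a high agent to a low one. A path with
both ends on the same side leaves them on that side. By induction, the
partition into high and low agents stays the same throughout the window.
Both parts are nonempty, so at some step a high agent has a low neighbor.
It then makes an offer to a low agent, who accepts an offer from a high
agent. The path containing this transfer runs from high to low, a
contradiction.
\end{proof}

We now combine the two procedures.

\begin{proposition}\label{prop:spread}
Let $k,\ell\le m^2$ and $g\le m$ be positive integers known to all, with
$\ell$ a multiple of $16$ and $\ell^2\ge2^{23}k$. Suppose that some agent
knows a message of $k$ words. A deterministic procedure of fixed length
\[O\Big(\Big(\ell(g+k+\ell)+\frac{mk^2}{\ell^2}\Big)\log m\Big)\]
windows makes the message known to at least $g$ agents.
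\end{proposition}

\begin{proof}
Let $N=m^2\ell+k\ell$, and let
\[R=\Big\lceil100\Big(\frac{\ell^2}k+\frac{g\ell}k+\frac{mk}{\ell^2}\Big)\Big\rceil .\]
The procedure has $R$ stages. Stage $r$ consists of $k$ windows of
balancing steps followed by pooling round $r$. Pooling does not change the
stacks, except when an agent becomes full. At the end there are $k\ell$
further windows, in each of which all full agents send a different one of
the last $k\ell$ symbols. The total length is as stated.

To make sure that these last symbols are new, the pooling rounds use only
the first $m^2\ell$ symbols. In each final window, some agent that is not
full then learns a new symbol, unless all agents are full. So if fewer than
$\ell$ agents are not full after the $R$ stages, all agents are full at the
end. It remains to rule out that, after the $R$ stages, fewer than $g$
agents are full and at least $\ell$ are not. Suppose that this happens. Let
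$S$ denote the current number of symbols in the stacks. We count three
kinds of stages.

{\it Stages with few symbols.} Suppose that $S<\ell^2/8$ at the start of
every balancing window of the stage. At each such time, fewer than $\ell/4$
stacks have height at least $\ell/2$. So some agent has height below
$\ell/2$, and at least $\ell/4$ of the levels $j=\ell/2,\ldots,\ell-1$ are
unoccupied. By Lemma \ref{lem:balance}, the sum
$\Phi=\sum_{j=\ell/2}^{\ell-1}\Phi_j$ increases by at least $k\ell/4$ during
the stage. At the start of the last such stage,
$\Phi\le(\ell/2)(\ell^2/8+g\ell)$. The number of these stages is therefore
at most $1+(\ell^2/4+2g\ell)/k$.

{\it Stages with many new full agents.} The number of stages in which more
than $\min\{k,\ell/16\}$ agents become full is at most
$g/k+16g/\ell\le17g\ell/k$.

{\it The remaining stages.} At some time in such a stage the stacks hold at
least $\ell^2/8$ distinct symbols. At most $\ell^2/16$ of them are discarded
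by the end of the stage. Hence $r\in\mathcal R$ and $W_r\ge\ell^2/16$. By
Lemma \ref{lem:pool}, the number of these stages is at most
\[\frac{16}{\ell^2}\big(3mk+2^{18}kR\big)\le\frac{48mk}{\ell^2}+\frac R2 .\]

The three counts add up to less than $R$, a contradiction.
\end{proof}

For $k\le m$, $g=m$ and $\ell$ of order $k^{2/3}$, the proposition delivers
the message to everyone in $O(mk^{2/3}\log m)$ windows.

\subsection{Dissemination Bounds}

We now allow many sources. An {\it item} is a value together with the name
of its owner, and it occupies one word. A {\it bundle} is a nonempty set of
items known to a single agent.

\begin{lemma}\label{lem:merge}
Suppose that there are $q\le m$ bundles whose holders and sizes are known to
all, and that the sizes sum to at most a known number $\Sigma\le m^2$. Then
a deterministic procedure delivers their union to all agents in
$\Ot\big((m+\Sigma)\Sigma^{2/3}+q\Sigma^{4/3}+qm\big)$ windows.
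\end{lemma}

\begin{proof}
Let $\ell=16\lceil2^8\Sigma^{2/3}\rceil$. If $q\ge2$, apply Proposition
\ref{prop:spread} to each bundle in turn, with $g=\lceil2m/q\rceil$. The
squares of the sizes sum to at most $\Sigma^2$, so this takes
\[\Ot\big(\ell(m+\Sigma+q\ell)+m\Sigma^2/\ell^2\big)\]
windows. Next, repeat the following flood until it finds no proposal. Each
agent that knows two unpaired bundles proposes their numbers, its own name
and the size of their union. The smallest proposal is adopted, and those
two bundles are paired. This takes at most $q$ floods.

No agent now knows two unpaired bundles. Each bundle is known to at least
$2m/q$ agents, so at most $q/2$ bundles are unpaired. Replacing each pair by
its union leaves at most $3q/4$ bundles and does not increase the sum of
the sizes. After $O(\log m)$ repetitions one bundle remains. We apply
Proposition \ref{prop:spread} to it with $g=m$.
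\end{proof}

It remains to cover the items by few bundles without much overlap. We do
this by removing the most widely known items first.

\begin{theorem}\label{thm:diss}
Suppose that $k_0$ agents hold one item each, where $k_0$ need not be known.
There is an algorithm that always delivers all items to all agents and
stops at all agents simultaneously. It takes $\Ot(Bm(1+k_0)^{2/3})$ steps,
both in expectation and with probability at least $1-m^{-3}$.
\end{theorem}

\begin{proof}
Let $\lambda=\lceil20\log_2m\rceil$. We describe an {\it attempt} with a guess
$1\le k<2m$. Let $g=\lceil m/k^{1/3}\rceil$.

First repeat the following $\lambda$ times. Each owner of an undelivered
item picks one of $2k$ slots uniformly at random. In each slot, the items
assigned to it are flooded for $g$ windows. This takes $\Ot(mk^{2/3})$
windows in all. Let $I_i$ be the set of items that agent $i$ has seen. These
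sets stay fixed for the rest of the attempt. The {\it multiplicity} of an
item is the number of sets $I_i$ that contain it.

Next run one phase for each $\rho=m,m/2,m/4,\ldots$ with $\rho\ge g$. Agent 1
draws $q=\lceil\lambda m/\rho\rceil\le2\lambda k^{1/3}$ names independently
and uniformly, and floods them one at a time. For each name $i$ drawn, the
undelivered items of $I_i$ form a bundle, whose size is flooded. Empty
bundles are ignored. If the sizes sum to more than $\Sigma=12\lambda k$, the
phase ends. Otherwise the bundles are delivered by Lemma \ref{lem:merge}.
Since $q\Sigma^{4/3}=\Ot(k^{5/3})$, an attempt always takes $\Ot(mk^{2/3})$
windows. The agents always agree on which items have been delivered.

Suppose that $k\ge k_0$. In each repetition of the first part, a given item
is alone in its slot with probability at least $1/2$. So its multiplicity is
at least $g$, except with probability $2^{-\lambda}$.

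We claim that at the start of phase $\rho$, every undelivered item has
multiplicity at most $\rho$. This is true for $\rho=m$. Assume it for some
$\rho$, and condition on the past. The names are drawn after the sets $I_i$
are fixed. So an undelivered item lies in more than $12\lambda$ bundles with
probability at most $2^{-12\lambda}$, because the expected number is at most
$2\lambda$. An undelivered item of multiplicity above $\rho/2$ lies in no bundle with
probability at most $e^{-\lambda/2}$. If neither event occurs for any item,
the phase delivers all items of multiplicity above $\rho/2$, which proves
the claim for $\rho/2$. In the last phase $\rho/2<g$. By a union bound over
items and phases, the attempt delivers everything with probability at least
$1-m^{-3}$.

The algorithm makes attempts with $k=1,2,4,\ldots$. After each one, it
floods to test whether an undelivered item remains. If the first attempt
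with $k\ge m$ fails, it floods the remaining items one at a time. The time is
always $\Ot(m^2)$ windows. It is $\Ot(m(1+k_0)^{2/3})$ windows if the first
attempt with $k\ge k_0$ succeeds.
\end{proof}

\section{Analysis of the Distributed Method}\label{sec:opt}

In this section we reduce the addition of $m$ numbers to the delivery of
far fewer items. We use the parameters
\[s=\lceil m^{5/8}\rceil,\qquad J=\lceil\log_2m\rceil,\qquad D=48J^2,\qquad
\nu=sD .\]
Since $m$ is large, $\nu<m$.

\subsection{Preliminary Relations}

Suppose that agent $i$ holds an integer amount $w_a(i)\ge0$ of each
{\it label} $a$, where the labels form a subset of $\M$. The {\it mass} of
label $a$ is $M_a=\sum_iw_a(i)$. We want to spread the labels while
preserving their masses. The network may send many labels to one agent, who
cannot report on all of them. We therefore let a crowded agent keep more of
each label.

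Fix an integer $\theta\ge1$. The {\it level} $\theta_i$ of agent $i$ is the
larger of $\theta$ and the $D$-th largest of its amounts $w_a(i)$, padded
with zeros if necessary. Its {\it excess} of label $a$ is
\[e_a(i)=(w_a(i)-\theta_i)_+ .\]
Fewer than $D$ labels have positive excess at $i$, and
\begin{equation}\label{eq:level}
\theta_i\le\theta+\frac1D\sum_aw_a(i).
\end{equation}

In a {\it spreading step}, each agent announces its positive excesses. The
following is then done for all labels $a$ in parallel. An agent that has a
neighbor with smaller excess makes an offer to a neighbor with the smallest
excess. An agent that receives offers accepts one from an offering agent
with the largest excess. An accepted offer from $i$ to $j$ moves
$\lfloor(e_a(i)-e_a(j))/4\rfloor$ units of label $a$. Levels and excesses are
then recomputed. Each link carries $O(D)$ numbers per exchange.

\begin{lemma}\label{lem:excess}
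If $M_a\le\nu\theta$, then after $\lceil24\nu^2\ln m\rceil$ windows of
spreading steps,
\[\sum_{i=1}^me_a(i)\le\frac{M_a}{m^2}+8m^3 .\]
\end{lemma}

\begin{proof}
An agent gives away only part of its excess. So an amount that is at least
$\theta_i$ before a step is still at least that value after it. This has two
consequences. Levels never decrease. Also, every agent with positive excess
holds more than $\theta$ units, so at most $\nu$ entries of the vector
$e=e_a$ are positive at any time.

Adding the transfers of one step to $e$ gives a vector $We$. Here $W$ is a
symmetric stochastic matrix with diagonal entries at least $1/2$, since each
agent takes part in at most two transfers, each of weight at most $1/4$.
Because levels do not decrease, the new excess vector is at most $We$ in
every entry. We call the difference {\it absorption}. It follows that the
sum $S_r$ of the $r$ largest entries of $e$ never increases.

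Fix a window and $r\le\nu$. Let $\Delta_r$ be the difference between the
$r$-th and $(r+1)$-st largest entries at the start of the window. We claim
that $S_r$ falls by at least $\Delta_r/8-1$ during the window. We may assume
that $\Delta_r>0$. Let $T$ be the set of agents with the $r$ largest entries,
and consider the first step with a link between $T$ and its complement.
Before this step, the largest entry outside $T$ does not increase, and the
smallest entry in $T$ falls by at most the total absorption in $T$.

Suppose that this absorption reaches $\Delta_r/2$ before the step. Stop it at
exactly that value. In the resulting vector, $T$ still holds the $r$ largest
entries and $S_r$ has fallen by $\Delta_r/2$. The claim follows by
monotonicity.

Otherwise, at the start of the step every entry in $T$ exceeds
$y=\max_{i\notin T}e(i)$ by at least $\Delta_r/2$. The endpoint of the link in
$T$ makes an offer to an agent outside $T$, who accepts an offer from $T$. No
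transfer enters $T$ from outside. So the sum of $We$ over $T$ is at most
$S_r-\lfloor\Delta_r/8\rfloor$. Now let $T'\ne T$ be another set of $r$ agents,
and let $v=W{\bf1}_{T'}$. The entries of $v$ lie in $[0,1]$ and sum to $r$, and
$v_i\le1/2$ for $i\in T\setminus T'$. Therefore
\[S_r-\sum_{i\in T'}(We)(i)=\sum_{i\in T}(1-v_i)(e(i)-y)+\sum_{i\notin T}v_i(y-e(i))
\ge\frac{\Delta_r}4 .\]
This proves the claim.

Let $V=S_1+\cdots+S_\nu$. The $(\nu+1)$-st largest entry is zero, so
$\sum_{r\le\nu}\Delta_r=\max_ie(i)\ge V/\nu^2$. One window thus replaces $V$ by at
most $(1-1/(8\nu^2))V+\nu$. Initially $V\le\nu M_a$. After the stated number of
windows, $V\le\nu M_a/m^3+8\nu^3$. The result follows because
$\sum_ie(i)=S_\nu\le V$ and $\nu<m$.
\end{proof}

\subsection{Exact Averaging}

The next proposition makes part of a sum known to all agents, and halves the
expected size of what is left.

\begin{proposition}\label{prop:pass}
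Suppose that the agents hold random integers $z_1,\ldots,z_m$ and know a
number $U\ge m^6$ with $E[\sum_i|z_i|]\le U$. Suppose that $m^2U$ and the
$z_i$ fit in a word, with room for a name. Then in $\Ot(m^{5/4})$ expected
windows they can compute an integer $Z$ known to all, and an integer $y_i$
known to agent $i$, such that
\[\sum_iz_i=Z+\sum_iy_i,\qquad\sum_i|y_i|\le m^2U,\qquad
E\Big[\sum_i|y_i|\Big]\le\frac U2 .\]
The first two relations hold surely.
\end{proposition}

\begin{proof}
Let $\theta=\lceil U/(mD)\rceil\le2U/(mD)$. Agent $a$ creates label $a$, with
all of its mass $M_a=|z_a|$ at $a$, and sets $y_a=0$. Every message about a
label includes its current mass and $\sgn z_a$. Call a label {\it light} if
$0<M_a\le sU/m$. Light labels satisfy $M_a\le\nu\theta$. The agents repeat the
following stage $J$ times.
\begin{enumerate}
\item Run the spreading steps of Lemma \ref{lem:excess} on the light labels.
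The other labels are ignored, also in the definition of the levels.
\item Agent 1 then draws a uniform string $\omega$ of
$\lceil\log_2(m+1)\rceil$ bits and floods it. Let
$\xi_a=(-1)^{\langle a,\omega\rangle}$, where $a$ is written in binary. These
signs are uniform, pairwise independent, and independent of the past.
\item Each agent $i$ subtracts $\sum_{a\ {\rm light}}\xi_a(\sgn z_a)w_a(i)$
from $y_i$. For each light $a$, it then multiplies $w_a(i)$ by $1+\xi_a$.
\end{enumerate}
The owner and the holders of a label can update its mass from $\omega$. Every
operation preserves the identity
\[\sum_iz_i=\sum_a(\sgn z_a)M_a+\sum_iy_i .\]
After the last stage, the owners deliver the nonzero numbers
$(\sgn z_a)M_a$ by Theorem \ref{thm:diss}, and $Z$ is their sum.

We first bound the remainder. A stage increases $\sum_i|y_i|$ by at most the
total light mass, which is at most $sU$. This gives the second relation. For
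the third, note that each $M_a$ is a martingale, so $E[\sum_aM_a]\le U$ at every
stage. Condition on the state after the spreading steps of a stage, and let
$F_i=\sum_{a\ {\rm light}}w_a(i)$. Write
$w_a(i)=e_a(i)+\min\{w_a(i),\theta_i\}$. By pairwise independence, the
conditional expectation of the absolute change in $y_i$ is at most
\[\sum_ae_a(i)+\Big(\sum_a\min\{w_a(i),\theta_i\}^2\Big)^{1/2}
\le\sum_ae_a(i)+\sqrt{\theta_iF_i},\]
where the sums run over light labels. By Lemma \ref{lem:excess},
\[E\Big[\sum_{i,a}e_a(i)\Big]\le\frac U{m^2}+8m^4\le\frac{9U}{m^2}.\]
By Eq.\ (\ref{eq:level}), $E[\sum_i\theta_i]\le m\theta+U/D\le3U/D$. The
Cauchy--Schwarz inequality then gives
\[E\Big[\sum_i\sqrt{\theta_iF_i}\Big]\le U\sqrt{3/D}=\frac U{4J}.\]
Summing over the $J$ stages, we obtain
$E[\sum_i|y_i|]\le9JU/m^2+U/4\le U/2$.

We next bound the time. The stages take $\Ot(s^2+m)$ windows. The expected
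number of labels with final mass above $sU/m$ is at most $m/s$. A label that is
light at the end has survived $J$ fair coin tosses, so the expected number of
such labels is at most $m2^{-J}\le1$. By Theorem \ref{thm:diss} and Jensen's
inequality, the delivery takes $\Ot(m(m/s)^{2/3})$ expected windows. Both $s^2$
and $m(m/s)^{2/3}$ have order $m^{5/4}$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:sum}
Let Assumptions \ref{as:state}--\ref{as:msg} hold, and let agent $i$ hold an
integer $u_i$ with $|u_i|\le2^b$. There is an algorithm that stops at all agents
simultaneously, always outputs $\sum_iu_i$ at every agent, and takes
$\Ot(bBm^{5/4})$ steps in expectation.
\end{theorem}

\begin{proof}
Start with $z_i=m^9u_i$ and $U=2^bm^{10}$. While $U\ge m^6$, apply Proposition
\ref{prop:pass}, replace $z$ by $y$, and halve $U$. This takes $O(b+\log m)$
applications, and all numbers have $b+O(\log m)$ bits. Let $\bar Z$ be the sum
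of the values $Z$ obtained. At the end,
\[m^9\sum_iu_i=\bar Z+\sum_iz_i,\qquad E\Big[\sum_i|z_i|\Big]\le m^6 .\]
The agents use a flood to test whether $\max_i|z_i|<m^8/2$. If so, then
$\sum_iu_i$ is the integer nearest to $\bar Z/m^9$. Otherwise they flood the
$u_i$ one at a time, in $m^2$ windows. By Markov's inequality, the second case
has probability at most $2/m^2$.
\end{proof}

To add vectors in $\re^n$, the agents run one copy of the algorithm per
coordinate, with messages $n$ times as long. They restart any copy that exceeds
twice the bound on its expected time. Each try succeeds with conditional
probability at least $1/2$, so all copies finish within
$\Ot(bBm^{5/4}\log(2n))$ expected steps. Real vectors are rounded first. If
their entries are bounded by $A$, an error of at most $\eta$ in the sum
requires $b=O(\log(2+mnA/\eta))$.

\subsection{Convergence Time for the Optimization Problem}

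Exact sums let all agents carry out the same centralized method. In this
subsection, $\Ot$ also hides powers of the logarithms of $n$, $1/\epsilon$ and
the constants of the problem.

\begin{theorem}\label{thm:opt}
Let Assumptions \ref{as:state}--\ref{as:msg} hold. In each of the following
cases, the agents can agree on a point $x\in X$ with $f(x)-f^*\le\epsilon$, using
messages of $\Ot(n)$ bits.
\begin{itemize}
\item[(a)] The subgradients of the $f_i$ have norm at most $L$. The set $X$ lies
in the ball of radius $R$ about the origin and contains a ball of radius $r>0$.
The constants $L,R,r$ are known. The expected number of steps is
$\Ot(Bm^{5/4}n^2)$.
\item[(b)] We have $X_i=X$ for all $i$. The $f_i$ are differentiable, and $f$ is
$\mu$-strongly convex with a $\kappa\mu$-Lipschitz gradient. The agents know
$\mu$, $\kappa$, a point $x(0)\in X$ and a bound $\Delta\ge f(x(0))-f^*$. The
expected number of steps is $\Ot(Bm^{5/4}\sqrt\kappa)$.
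\end{itemize}
\end{theorem}

\begin{proof}
(a) The agents run the central-cut ellipsoid method, starting from the ball of
radius $R$. Each cut multiplies the volume by at most $e^{-1/(2n+2)}$ \cite{GLS}.
A center $x$ with $\|x\|>R$ is cut by the vector $x$. Otherwise the agents flood
the smallest name $i$ with $x\notin X_i$, together with the unit vector along
$x-P_{X_i}[x]$, and they cut by this vector. If there is no such name, they add
their subgradients and cut by the sum. They also add the values
$f_i(x)-f_i(0)$. Each of these quantities is computed with error at most $\eta$.

Let $\gamma=\min\{1,\epsilon/(8mLR)\}$, and choose $\eta\le\epsilon/4$ with
$2R\eta\le\min\{\gamma r/2,\epsilon/4\}$. Take the ball of radius $r/2$ concentric
with the given ball in $X$, and let $Y$ be its image under
$y\mapsto x^*+\gamma(y-x^*)$. Every $y\in Y$ has $f(y)\le f^*+\epsilon/4$, and the
ball of radius $\gamma r/2$ about $y$ lies in $X$. So a cut at an infeasible
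center retains $Y$. A cut at a feasible center $x$ retains $Y$ unless
$f(x)\le f^*+\epsilon/2$. Comparing volumes, a feasible center of the latter kind
occurs within $O(n^2\log(2R/(\gamma r)))$ cuts. The feasible center with the
smallest computed value has error at most $\epsilon/2+2\eta\le\epsilon$. Theorem
\ref{thm:sum} bounds the time per cut.

(b) The agents run the accelerated projected gradient method. If every gradient
has error at most $\eta$, then by \cite[Proposition 4]{SLB} its iterates satisfy
\[f(x(q))-f^*=O\Big((1-\kappa^{-1/2})^q\Delta+\kappa\eta^2/\mu\Big).\]
So $\Ot(\sqrt\kappa)$ gradients suffice, with $\eta$ of order
$\sqrt{\mu\epsilon/\kappa}$. The same bound keeps the query points within distance
$O(\sqrt{(\Delta+\epsilon)/\mu})$ of $x(0)$. Each $\nabla f_i$ is
$\kappa\mu$-Lipschitz, because $f_i$ and $f-f_i$ are convex. Hence the rounded
local gradients have $\Ot(1)$ bits per coordinate, and the agents can agree on
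this length by a flood. Theorem \ref{thm:sum} bounds the time per gradient.
\end{proof}

In both methods, all agents hold the same estimate at every step. Consider the
link model of \cite{LOF} with bidirectional links. Each backbone link is then
present with conditional probability at least a constant $\delta$, however fast
the link probabilities decay with distance. With
$B=\lceil\delta^{-1}\ln(m^2T/p)\rceil$, the first $T$ windows satisfy Assumption
\ref{as:conn} with probability at least $1-p$. Our bounds, however, use neither a
backbone nor a probabilistic model of the links.

\section{Conclusions}\label{sec:concl}

We showed that quadratic time is not necessary for accurate averaging or convex
optimization over time-varying networks, even when messages are short and the
network reacts to the complete state of the agents. Exact sums take about
$m^{5/4}$ steps, and all-to-all exchange takes about $m^{5/3}$ steps.

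We have not shown that these exponents are optimal. The only lower bound we know
in this model is the linear one given by a line graph. By the proof of
Proposition \ref{prop:pass}, delivery of $k$ items in $\Ot(mk^\beta)$ windows,
for some $0\le\beta\le1$, would give averaging with exponent
$2(1+\beta)/(2+\beta)$. Nearly linear dissemination would thus imply nearly
linear averaging. Our algorithms also use names, bidirectional links, three
exchanges per step, and memory polynomial in $m$. It would be useful to know
which of these can be removed without changing the exponents.

\end{document}
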